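\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Hysteresis and Constant Recourse\\ in Load Balancing and Dynamic Edge Orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether an online algorithm can keep the maximum load of $n$ machines within a constant factor of the optimum, while reassigning each job a constant number of times on average. When jobs only arrive, the answer is yes. We give a deterministic $(2+\epsilon)$-competitive algorithm for unrelated machines whose amortized recourse depends only on $\epsilon$. Earlier constant-competitive algorithms had logarithmic recourse. Our algorithm resembles the discrete proximal step that Cosson and Massouli\'e designed for metrical task systems. When jobs also depart, the answer is no. Orienting a dynamic forest with constant out-degree requires $\Omega(2^{\log^* n})$ flips per update, even offline, which settles a question going back to Brodal and Fagerberg (1999). We also show that their algorithm can keep both the out-degree and the amortized number of flips below $2^{2^{\Ocal(\log^* n)}}$ on graphs of bounded arboricity. The previous bound was $\Ocal(\sqrt{\log n})$.
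\end{abstract}

\section{Introduction}

An online algorithm that assigns jobs to machines irrevocably must lose a logarithmic factor in the maximum load \cite{ANR,AAFPW}. A long line of work seeks to remove this loss by allowing a few jobs to be reassigned \cite{Wes,GKS,KLS}. The natural goal is a constant competitive ratio together with a constant number of reassignments per job. In this paper, we decide whether this goal can be met in two standard settings.

Our algorithm for arrivals resembles a method of Cosson and Massouli\'e \cite{CM}. To discretize a fractional strategy for metrical task systems, they choose each new configuration by minimizing a potential plus the cost of getting there. This proximal step creates \textit{hysteresis}: a move is made only when it pays for itself. Movement is then charged to the variation of the potential, and the quality of the configuration follows from the absence of a profitable move. We let every job take such a step, using machine prices as the potential.

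\textit{Load balancing with recourse.} There are $n$ machines, and $m$ jobs arrive one at a time. Job $j$ has a size $p_{ij}\in(0,+\infty]$ on machine $i$, finite for some $i$, and a reassignment cost $c_j>0$. After each arrival, every job must be on some machine. The load of a machine is the total size of its jobs, and $\OPT(t)$ is the smallest possible maximum load for the first $t$ jobs. An algorithm is $\gamma$-competitive if its maximum load is at most $\gamma\,\OPT(t)$ for all $t$. It pays $c_j$ each time it reassigns job $j$. It has \textit{recourse} $F$ if, for all $t$, it pays at most $F\sum_{j\le t}c_j$ during the first $t$ arrivals. The usual amortized recourse is the case $c_j=1$.

\textit{Dynamic edge orientation.} A simple graph on $n$ vertices starts empty and undergoes edge insertions and deletions. Its arboricity is at most $\alpha$ at all times. After each update, the edges must be oriented so that every out-degree is at most $\Delta$. Reversing an edge is called a \textit{flip}, and the recourse is the number of flips divided by the number of insertions. This is a basic case of load balancing with departures: vertices are machines, edges are unit jobs with two possible machines, and an edge points away from the machine that holds it.

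\subsection{Main contributions}

Our first result concerns arrivals.

\begin{theorem}[Section \ref{sec:arrivals}]\label{th:arrivals}
For any $\epsilon\in(0,1]$, there is a deterministic $(2+\epsilon)$-competitive algorithm for load balancing on unrelated machines with recourse $\Ocal(\epsilon^{-2}\log(2/\epsilon))$, for arbitrary reassignment costs.
\end{theorem}

The best earlier guarantees that we know of are due to Krishnaswamy, Li and Suriyanarayana \cite{KLS}. They obtain either ratio $2+\epsilon$ with recourse $\Ocal_\epsilon(\log nm)$, or ratio $\Ocal(\log\log nm/\log\log\log nm)$ with constant recourse, and they leave open whether both can be constant. No deterministic algorithm with constant recourse has a ratio below $2$ (Proposition \ref{prop:two}).

For dynamic orientation, Brodal and Fagerberg \cite{BF} achieve out-degree $\Ocal(\alpha)$ with recourse $\Ocal(\log n)$. To our knowledge, it has been open since then whether this recourse can be made constant, even for forests. We show that it cannot.

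\begin{theorem}[Section \ref{sec:lower}]\label{th:lower}
There is a constant $c$ such that, for all $n\ge2$ and $\Delta\ge1$, some dynamic forest on $n$ vertices requires recourse at least $2^{\log^* n-\log^*\Delta-c}-2$ from every sequence of orientations of out-degree at most $\Delta$, even one chosen offline.
\end{theorem}

A forest always has an orientation of out-degree at most $1$, so Theorem \ref{th:arrivals} cannot be extended to departures. For orientations, however, it comes very close to extending.

\begin{theorem}[Section \ref{sec:departures}]\label{th:upper}
For any fixed $\ell\ge1$, the algorithm of \cite{BF} maintains out-degree $\Ocal(\alpha\log^{(\ell)}n)$ with constant recourse, where $\log^{(\ell)}$ is the $\ell$-fold logarithm. It also maintains out-degree $\alpha f(n)$ with recourse $f(n)$, for some $f(n)=2^{2^{\Ocal(\log^* n)}}$.
\end{theorem}

The case $\ell=1$ is due to Kowalik \cite{Kow}. The best earlier trade-off that we know of has out-degree $\Ocal(\alpha\beta)$ and recourse $\Ocal((\log n)/\beta)$, for $1\le\beta\le\log n$ \cite{HTZ}. It bounds the quantity in the next statement by $\Ocal(\sqrt{\log n})$.

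\begin{corollary}[of Theorems \ref{th:lower} and \ref{th:upper}]\label{cor:both}
Let $\varphi(n)$ be the least integer such that every dynamic forest on $n$ vertices can be oriented with out-degree and recourse at most $\varphi(n)$. Then
\[
2^{(1-o(1))\log^* n}\le\varphi(n)\le 2^{2^{\Ocal(\log^* n)}}.
\]
\end{corollary}

\subsection{Other applications}

In the restricted assignment model, job $j$ has the same size $p_j$ on all the machines that can run it. Taking $c_j=p_j$ in Theorem \ref{th:arrivals} gives ratio $2+\epsilon$ while migrating only $\Ocal_\epsilon(1)$ times the volume that has arrived.

Orientations are also a building block of dynamic graph algorithms. The algorithm of \cite{BF} spends constant time per flip, and it finds an edge by scanning two lists of length at most $\Delta$. Theorem \ref{th:upper} thus gives plain adjacency lists with query time and amortized update time $\Ocal(\alpha f(n))$. Through the reduction of \cite{NS}, the same update time is enough to maintain a maximal matching deterministically. On planar graphs, this replaces the $\Ocal(\sqrt{\log n})$ bound of \cite{HTZ} by a function that grows more slowly than every fixed iterate of the logarithm.

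\subsection{Related works}

Gupta, Kumar and Stein \cite{GKS} obtained a constant ratio with constant recourse for arriving unit jobs, and ratio $\Ocal(\log\log nm)$ for restricted assignment. General reassignment costs were considered in \cite{Wes,BEM}. The algorithms of \cite{KLS} maintain a fractional assignment with constant recourse and then round it, and it is the rounding that causes their non-constant losses. We never round: a fractional assignment appears only in the analysis, as a bound on the prices. Our reduction to a known optimum follows \cite{KLS}.

A similar proximal step, including the rule that ties are resolved by moving, appears in \cite{CM}. It was later applied to the $k$-server problem in \cite{CC}. In both works the potential is a transport distance to a fractional strategy. Raising prices under an additive tolerance is the principle of the auction algorithm \cite{Ber}, and related ideas give a combinatorial offline $2$-approximation for unrelated machines \cite{GMW}. Monotone dual variables also drive the analyses of \cite{GKS,KLS}.

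Brodal and Fagerberg \cite{BF} showed that their algorithm is competitive with any offline sequence of orientations whose out-degree is smaller by a constant factor. The bounds of \cite{BF,Kow,HTZ} come from explicit offline sequences, and worst-case bounds are studied in \cite{KKPS,BB}. Theorem \ref{th:upper} changes only the analysis. We view each edge as a task system with two states, cut its life into phases as in \cite{BLS}, and show that many phases force a dense subgraph. This part needs tools that are not in \cite{CM}. The recursions behind Theorems \ref{th:lower} and \ref{th:upper} are modeled on the stepping-up lemma of Ramsey theory \cite{EHR} and on deterministic coin tossing \cite{CV}. Lemma \ref{lem:chains} uses the rank groups of union-find \cite{HU}, and it is a tree analogue of the stabbing of interval chains \cite{AKNSS}.

\subsection{Notations and preliminaries}

We write $[N]=\{1,\dots,N\}$. Logarithms have base $2$, and $\log^* N$ is the number of times $\log$ must be applied to $N$ to reach a value at most $1$. Let $\lg N=\lfloor\log N\rfloor+1$. Its iterates satisfy $\lg^{(\ell)}N\le2$ for some $\ell=\log^*N+\Ocal(1)$. In a graph of arboricity at most $\alpha$, any $k$ vertices span at most $\alpha k$ edges, and we use nothing else about arboricity.

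We arrange the positive integers in the usual infinite binary search tree. The \textit{height} $h(x)$ is the largest $k$ such that $2^{k-1}$ divides $x$, and we set $x^\pm=x\pm2^{h(x)-1}$. A node $x$ is an \textit{ancestor} of $y$ if $x^-<y<x^+$, so every node is its own ancestor. A node $y$ has exactly one ancestor of each height $k\ge h(y)$, and these ancestors form the \textit{branch} of $y$. A \textit{chain} is a nonempty finite subset of a branch. A \textit{segment} is a chain whose heights are consecutive.

Between two integers of equal height lies one of larger height. Hence every finite nonempty interval has a unique highest element, which we call its \textit{apex}. If $x$ is the apex, then $x^-$ and $x^+$ are outside the interval, so $x$ is an ancestor of all its elements.

\paragraph{Paper outline} Section \ref{sec:arrivals} introduces the proximal step and proves Theorem \ref{th:arrivals}. Section \ref{sec:departures} proves Theorem \ref{th:upper}. Section \ref{sec:lower} contains the lower bounds and the questions that remain open.

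\section{Proximal method for arriving jobs}\label{sec:arrivals}

We first assume that a target load is given, and then remove this assumption.

\subsection{A known target load}

Fix $T>0$ and $\delta\in(0,1]$, and let $M_j=\{i:p_{ij}\le T\}$. Following \cite{LST}, a set of jobs is \textit{$T$-feasible} if there are weights $y_{ij}\ge0$, for $i\in M_j$, such that $\sum_{i\in M_j}y_{ij}=1$ for every job and $\sum_{j:\,i\in M_j}p_{ij}y_{ij}\le T$ for every machine.

Each machine has a price $\lambda_i\ge0$. The proximal step of a job $j$ that is on machine $x_j$ is to select a machine in
\begin{equation}\label{eq:prox}
\argmin_{i\in M_j}\ \ p_{ij}\lambda_i+c_j\,\mathbf 1\{i\ne x_j\},
\end{equation}
with ties resolved by leaving $x_j$. In other words, the job leaves exactly when its \textit{regret}
\[
r_j=p_{x_jj}\lambda_{x_j}-\min_{i\in M_j}p_{ij}\lambda_i
\]
reaches $c_j$. Algorithm \ref{alg:main} starts with all prices at zero, and raises the price of an overloaded machine until enough jobs leave. The jobs that leave wait in a list and are placed one at a time. This prevents them from piling up on another machine.

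\begin{algorithm}[H]
\caption{Arrival of a job, for a target load $T$}\label{alg:main}
Put the new job in the waiting list\;
\While{the waiting list is not empty}{
Take a job $j$ from the list and place it on a machine $i\in\argmin_{i'\in M_j}p_{i'j}\lambda_{i'}$\;
\While{the load of $i$ exceeds $(2+\delta)T$}{
Raise $\lambda_i$, possibly by zero, until some job $j'$ on $i$ has $r_{j'}=c_{j'}$\;
Evict $j'$ to the waiting list\;
}}
\end{algorithm}

\begin{proposition}\label{prop:known}
Suppose that the jobs given so far are $T$-feasible, and let $C=\sum_jc_j$. Then Algorithm \ref{alg:main} terminates with all loads at most $(2+\delta)T$, and the total cost of its evictions is at most $4C/\delta$.
\end{proposition}

\begin{proof}
By feasibility, an overloaded machine holds a job $j$ with $|M_j|\ge2$. The regret of this job grows without bound with the price of the machine, so every price increase is finite. Let $L_i$ denote the load of machine $i$. Three properties hold throughout the execution.
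\begin{enumerate}
\item[(a)] Every placed job has $r_j\le c_j$. Indeed, the regret is zero at placement. It can increase only with the price of the job's own machine, and that increase stops when equality is reached.
\item[(b)] If $\lambda_i>0$, then $L_i\ge(1+\delta)T$. Indeed, the price rises only when $L_i>(2+\delta)T$. A job is removed only under the same condition, and its size is at most $T$.
\item[(c)] We have $L_i\le(3+\delta)T$, because all loads are at most $(2+\delta)T$ just before a placement.
\end{enumerate}

\textit{Prices.} Using (b), then (a), and then the weights $y_{ij}$, we get
\[
(1+\delta)T\sum_i\lambda_i\le\sum_iL_i\lambda_i\le\sum_j\Big(c_j+\min_{i\in M_j}p_{ij}\lambda_i\Big)\le C+\sum_j\sum_{i\in M_j}y_{ij}p_{ij}\lambda_i\le C+T\sum_i\lambda_i.
\]
Therefore $T\sum_i\lambda_i\le C/\delta$ at all times.

\textit{Movement costs.} Consider a stay of job $j$ on machine $i$ that ends with an eviction. During this stay, $r_j$ goes from $0$ to $c_j$. Since no price decreases, $p_{ij}\lambda_i$ grows by at least $c_j$. Now, raising $\lambda_i$ by an amount $\theta$ increases these quantities by $L_i\theta$ in total, over the jobs on $i$. By (c), the evictions cost at most
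\[
(3+\delta)T\sum_i\lambda_i\le 4C/\delta.
\]
All costs are positive, so there are finitely many evictions. When the algorithm stops, no load exceeds $(2+\delta)T$.
\end{proof}

\subsection{An unknown optimum}

\begin{proof}[Proof of Theorem \ref{th:arrivals}]
Let $T^*(t)$ be the least $T$ for which the first $t$ jobs are $T$-feasible. It can be computed by linear programming, it is non-decreasing in $t$, and $T^*(t)\le\OPT(t)$. Set $\delta=\epsilon/10$ and $T_q=(1+\delta)^q$. Let $K$ be the least integer with $(1+\delta)^K\ge\delta^{-2}$. The \textit{stage} of job $t$ is the least $q\in\mathbb Z$ with $T_q\ge T^*(t)$.

When the first job of a stage $q$ arrives, we start a new run of Algorithm \ref{alg:main} with target $T_q$. This run receives all the jobs of stages $q-K+1,\dots,q$, including those still to come in stage $q$. A job of a stage $q'\le q-K$ is frozen: it goes back for good to the machine it occupied at the end of stage $q'$.

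\textit{Loads.} By Proposition \ref{prop:known}, the frozen jobs of stage $q'$ put a load of at most $(2+\delta)T_{q'}$ on each machine. In stage $q$, every load is therefore at most
\[
(2+\delta)\Big(T_q+\sum_{q'\le q-K}T_{q'}\Big)\le(2+\delta)(1+\delta+\delta^2)\,T_q\le(2+\epsilon)\,\OPT(t),
\]
where the last step uses $T_q\le(1+\delta)\OPT(t)$.

\textit{Movement costs.} Each job takes part in at most $K$ runs and is frozen at most once. Counting its first placement in each run as a move, the recourse is at most $K(1+4/\delta)+1=\Ocal(\epsilon^{-2}\log(2/\epsilon))$.
\end{proof}

\section{Almost constant recourse for dynamic orientation}\label{sec:departures}

Departures destroy property (b), since a machine may empty while its price stays high. A natural remedy is to forget prices as soon as they have been used. In the orientation problem, let an overloaded vertex raise its price from $0$ to $1$, let its edges take the step \eqref{eq:prox}, and set the price back to $0$. All the edges held by the vertex then leave it. This is exactly the rule of \cite{BF}:
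\begin{quote}
Orient a new edge arbitrarily. While some vertex has out-degree larger than $\Delta$, \textit{reset} it, that is, flip all of its outgoing edges.
\end{quote}

An edge flips often only if the resets of its two endpoints interleave often. If this happens for many edges, we would like to exhibit a dense subgraph. The difficulty is that these edges need not be present at the same time. We therefore let each vertex name a few instants, based only on its own reset times, in such a way that two vertices whose resets interleave always name a common instant.

\begin{theorem}\label{th:reset}
There is a constant $c$ such that, for all $n\ge2$ and $\ell\ge0$, the reset rule with a threshold
\[
\Delta\ge\alpha\cdot2^{12^\ell+3}\,(c\log^*n)^\ell\,\lg^{(\ell)}n
\]
terminates after each update and has recourse at most $2^{12^\ell+2}$.
\end{theorem}

The first claim of Theorem \ref{th:upper} follows by applying this with $\ell+1$. The second follows by taking $\ell=\log^*n+\Ocal(1)$.

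\begin{proof}
Let $s=2^{12^\ell}-1$ and $A=(c\log^*n)^\ell\lg^{(\ell)}n$. For a large enough $c$, Lemma \ref{lem:sketch} below assigns to each $X\subseteq[n]$ a set $S(X)\subseteq[n]$ of size at most $A|X|$, with the following property. If $X$ and $Y$ both meet each of $s$ disjoint intervals, then $S(X)\cap S(Y)$ meets the convex hull of these intervals.

Consider any finite prefix of the execution, with $m$ insertions, $R$ resets and $\Phi$ flips. An edge that is inserted again counts as a new edge. Cut the resets into epochs of $n$ consecutive resets, the last epoch being possibly shorter.

\textit{One epoch.} Number the resets of the epoch from $1$, and let $X_v\subseteq[n]$ be the set of resets of vertex $v$. For an edge $e=uv$, let $w_e$ count the $z\in S(X_u)\cap S(X_v)$ such that $e$ is present at reset $z$.

The flips of $e$ are caused alternately by $u$ and by $v$. Hence $2s$ consecutive flips define $s$ disjoint intervals that meet both $X_u$ and $X_v$, and $e$ is present throughout their convex hull. Each such block of flips contributes to $w_e$, and disjoint blocks contribute distinct instants. So $e$ flips at most $2s(w_e+1)$ times in the epoch.

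For a fixed $z$, the edges that count $z$ are present simultaneously, and their endpoints lie in $\{v:z\in S(X_v)\}$. The arboricity bound gives
\[
\sum_ew_e\le\alpha\sum_z|\{v:z\in S(X_v)\}|=\alpha\sum_v|S(X_v)|\le\alpha A\sum_v|X_v|.
\]

\textit{All epochs.} An edge that flips in several epochs is present at the first reset of each of them, except possibly the earliest. At most $\alpha n$ edges are present at once, and there are at most $R/n$ epochs after the first. So there are at most $m+\alpha R$ pairs made of an edge and an epoch in which it flips. Summing over these pairs,
\[
\Phi\le2s(\alpha AR+m+\alpha R)\le4s\alpha AR+2sm.
\]
Each reset flips more than $\Delta\ge8s\alpha A$ edges, so $4s\alpha AR\le\Phi/2$. We conclude that $\Phi\le4sm$. Since this holds for every prefix, the rule terminates.
\end{proof}

To state the two lemmas, set $b_0=0$ and $b_{g+1}=b_g+\lceil2^{b_g/2}\rceil$. We call $\{b_g,\dots,b_{g+1}-1\}$ the $g$-th \textit{group}. Let $B(N)$ be $5$ plus the number of groups that meet $[0,\log N]$. The function $B$ is non-decreasing, and $B(N)=\Ocal(\log^*N)$ for $N\ge2$.

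\begin{lemma}\label{lem:sketch}
Let $N\ge1$, $\ell\ge0$ and $s=2^{12^\ell}-1$. One can assign to each $X\subseteq[N]$ a set $S(X)\subseteq[N]$ with
\[
|S(X)|\le(4B(N))^\ell\,\lg^{(\ell)}(N)\,|X|,
\]
such that the following holds. If $X$ and $Y$ both meet each of $s$ disjoint intervals of $[N]$, then $S(X)\cap S(Y)$ meets the convex hull of these intervals.
\end{lemma}

\begin{proof}
We use induction on $\ell$. For $\ell=0$, take $S(\emptyset)=\emptyset$ and $S(X)=[N]$ otherwise. For $\ell\ge1$, let $p=2^{12^{\ell-1}}$, so that $s=p^{12}-1$. The heights of the elements of $[N]$ lie in $[\lg N]$. Let $S'$ be the map given by the induction hypothesis on $[\lg N]$, which requires $p-1$ intervals.

\textit{Construction.} Let $C(X)$ be the set of apexes of the intervals $[t,t']$, for $t<t'$ in $X$. Each of them is also the apex of such an interval with $t,t'$ consecutive in $X$, so $|C(X)|\le|X|$. Let $\Lcal(X)$ be the family of chains given by Lemma \ref{lem:chains} for $C(X)$. The set $S(X)$ consists of $C(X)$ and of the following points. For each $L\in\Lcal(X)$ and each $k\in S'(h(L))$, let $y$ be the ancestor of height $k$ of the lowest node of $L$, if it exists. We add those of $y^-,y,y^+$ that lie in $[N]$.

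If $|S'(Z)|\le A'|Z|$ for all $Z$, with $A'\ge1$, then $|S(X)|\le(1+3A'B(N))|X|\le4B(N)A'|X|$. This proves the size bound.

\textit{A common apex or a common branch.} Let $X$ and $Y$ both meet the intervals $J_1<\dots<J_s$. By extending each interval up to the next one, we may assume that they are adjacent. Let $z_i$ be the apex of $J_i$, and let $k_i=h(z_i)$. We have $k_i\ne k_{i+1}$, because $J_i\cup J_{i+1}$ has a unique apex.

If $k_{i-1}<k_i>k_{i+1}$ for some $i$, then $z_i$ is the apex of every interval that starts in $J_{i-1}$ and ends in $J_{i+1}$. Thus $z_i\in C(X)\cap C(Y)$, and we are done.

Otherwise, the sequence $(k_i)$ first decreases and then increases, so it has a monotone run of length $r\ge s/2\ge2p^9+1$. We keep only the intervals of this run, and renumber them so that $k_1<\dots<k_r$. They now go either from left to right or from right to left. In both cases $z_i$ is the apex of $J_1\cup\dots\cup J_i$, so all the $z_i$ lie on the branch of $z_1$.

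For $2\le i<r$, pick $t\in X\cap J_1$ and $t'\in X\cap J_{i+1}$. The interval between $t$ and $t'$ contains $z_i$ and is contained in $J_1\cup\dots\cup J_{i+1}$. Its apex is therefore an ancestor of $z_i$ of height at most $k_{i+1}$. The same holds for $Y$. Taking $i=2,4,\dots,2p^9$, we obtain $p^9$ disjoint segments of the branch, between $z_1$ and $z_r$, that meet both $C(X)$ and $C(Y)$.

\textit{Recursion on the heights.} By Lemma \ref{lem:chains}, after these segments are extended to be adjacent, some $L\in\Lcal(X)$ meets $p^3$ of them. We keep these $p^3$ segments and extend them to be adjacent again. Then some $L'\in\Lcal(Y)$ meets $p$ of them. We now have $p$ disjoint segments, between $z_1$ and $z_r$, that meet both $L$ and $L'$.

Apply the induction hypothesis to the heights of the upper $p-1$ segments. It gives some $k\in S'(h(L))\cap S'(h(L'))$ that is at most $k_r$ and exceeds all the heights in the lowest segment. Both chains meet this lowest segment. So their lowest nodes have the same ancestor $y$ of height $k$, namely the ancestor of $z_1$ of that height.

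If $k=k_r$, then $y=z_r$ is the required common point. Otherwise the open interval $(y^-,y^+)$ contains $z_1$ but not $z_r$. One of its two endpoints then lies in the closed interval between $z_1$ and $z_r$, and this endpoint belongs to $S(X)\cap S(Y)$.
\end{proof}

\begin{lemma}\label{lem:chains}
For any $C\subseteq[N]$, there is a family of chains contained in $C$, of total size at most $B(N)|C|$, with the following property. For any $p\ge2$ and any partition of a segment into $p^3$ segments that all meet $C$, some chain of the family meets at least $p$ of them.
\end{lemma}

\begin{proof}
View $C$ as a forest, in which the parent of a node is its lowest proper ancestor in $C$. In this proof, all nodes are nodes of $C$. The \textit{rank} of a node with $D$ descendants, itself included, is $\lfloor\log D\rfloor$. The group of a node is the group of its rank. Ranks do not decrease going up, and a node has at most one child of its own rank. So $C$ splits into maximal paths of constant rank. We call the highest node of such a path a \textit{top}. The tops of rank $r$ have disjoint sets of descendants, so there are at most $|C|/2^r$ of them.

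The family consists of the nonempty sets of the following three types.
\begin{enumerate}
\item The maximal paths of constant rank. Their total size is $|C|$.
\item For each top $x$, the set of its lowest ancestors of each larger rank within the group of $x$. If $x$ has rank $r$, this set has at most $2^{r/2}$ nodes. The total size is at most $|C|\sum_{r\ge0}2^{-r/2}\le4|C|$.
\item For each node $x$, the set of its lowest ancestors in each group. The total size is at most $(B(N)-5)|C|$.
\end{enumerate}

Let $\sigma_1,\dots,\sigma_{p^3}$ be the segments, from the lowest to the highest, and let $x_i$ be the highest node of $C$ in $\sigma_i$. Suppose that $x_i$ has a larger rank than $x_{i-1}$. Then the lowest ancestor of $x_1$ with the rank of $x_i$ is strictly above $x_{i-1}$, so it lies in $\sigma_i$. The same observation holds with groups in place of ranks.

If $p$ of the $x_i$ have equal rank, a chain of the first type contains them. If the $x_i$ visit at least $p$ groups, the chain of the third type associated with $x_1$ meets $p$ segments, by the observation. In the remaining case, some group contains at least $p^3/(p-1)^2>p$ distinct ranks of the $x_i$. Take an $x_i$ with the smallest of these ranks, and let $x$ be the top of its path. By the observation, the chain of the second type associated with $x$ meets a different segment for each of the other ranks. There are at least $p$ such ranks.
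\end{proof}

\section{Lower bounds and open directions}\label{sec:lower}

\subsection{The ratio 2 for arriving jobs}

The following argument is due to \cite{GKKV}. We recall it to show that the constant in Theorem \ref{th:arrivals} cannot be lowered, whatever the running time.

\begin{proposition}\label{prop:two}
Any deterministic algorithm with competitive ratio smaller than $2$ has recourse $\Omega(\log n)$, even for arriving unit jobs with two possible machines.
\end{proposition}

\begin{proof}
Let $n$ be a power of $2$. The jobs will be the edges of disjoint paths, so all loads must stay at most $1$. A path with $k$ vertices then has exactly one empty machine, whose position determines the assignment. One end of the path is at distance at least $(k-1)/2$ from it. Joining two paths with $k$ vertices by these ends forces at least $(k-1)/2$ moves. We join all paths in pairs for $k=1,2,4,\dots,n/2$. This uses $n-1$ jobs, and every round after the first forces at least $n/8$ moves.
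\end{proof}

\subsection{Lower bound for dynamic forests}

We now reverse the recursion of Lemma \ref{lem:sketch}. We build a graph of large degree whose vertices have interleaved sets of marked times, but in which only a forest is present at any one time.

Fix an integer $d\ge4$. For odd $s$, an \textit{$s$-system} consists of a simple $d$-regular bipartite graph $(U\cup V,E)$, a set of times $[N]$, and a set of \textit{marks} $X_w\subseteq[N]$ for each vertex $w$. It must satisfy two conditions.
\begin{enumerate}
\item[(i)] For each edge $uv$ with $u\in U$, the sets $X_u$ and $X_v$ are disjoint and have $s$ elements in total. These elements alternate between the two sets, starting and ending in $X_u$. The edge is said to be \textit{present} during $[\min X_u,\max X_u]$.
\item[(ii)] At each time, the present edges are given an acyclic orientation of out-degree at most $1$. Each $u\in U$ has out-degree $0$ at the times $\min X_u$ and $\max X_u$.
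\end{enumerate}
The present edges always form a forest, because a cycle in which all out-degrees are at most $1$ is a directed cycle.

\begin{proof}[Proof of Theorem \ref{th:lower}]
Let $d=4\Delta$. The complete bipartite graph with $U=[d]$, $|V|=d$ and $N=d$ is a $1$-system: take $X_u=\{u\}$ and $X_v=\emptyset$, and orient the edges towards $U$. Applying Lemma \ref{lem:double} below $k$ times gives an $s$-system with $s=2^{k+1}-1$.

\textit{Size.} The numbers of times and of vertices satisfy $N_{k+1}=(d+2)^{N_k}$ and $n_{k+1}=n_kd^{N_k}$, with $N_0=d$ and $n_0=2d$. By induction, $n_k\le N_k^2$. Since $N_k\ge d\ge4$, we also have $\log(N_{k+1}^3)\le N_k^3$. Hence $\log^*n_k\le k+\log^*(d^3)$. For a suitable integer constant $c$, we can thus take $k=\log^*n-\log^*\Delta-c$ and have $n_k\le n$. If this value of $k$ is negative, there is nothing to prove.

\textit{Flips.} We go through the times in order. Between two consecutive times, we first delete the edges that cease to be present and then insert the new ones. The graph is always a forest, and each edge is inserted once.

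Consider any sequence of orientations of out-degree at most $\Delta$. There are $s|E|$ pairs made of an edge and a mark of one of its endpoints. Call a pair \textit{bad} if the edge points away from that endpoint at that time. Each mark of a vertex is in $d$ pairs, and at most $\Delta$ of them are bad. So at most $s|E|/4$ pairs are bad.

The $s$ marks of an edge define $s-1$ gaps. The edge must flip in every gap whose two ends are not bad, since it points towards a different endpoint at each end. The number of flips is therefore at least
\[
(s-1)|E|-2\cdot\frac{s|E|}{4}\ge(2^k-2)|E|.\qedhere
\]
\end{proof}

Deleting the remaining edges and repeating the sequence gives arbitrarily long instances, so an additive constant in the number of flips would not help.

\begin{lemma}\label{lem:double}
If there is an $s$-system with $N$ times and $n$ vertices, then there is a $(2s+1)$-system with $(d+2)^N$ times and $nd^N$ vertices.
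\end{lemma}

\begin{proof}
For $u\in U$, let $b(u)=\min X_u$, and label the edges of $u$ bijectively by the residues modulo $d$.

\textit{Graph.} The new vertices are the pairs $(w,x)$, where $w$ is an old vertex and $x\in[d]^N$ is a word. The pair is on the same side as $w$. For each old edge $uv$ and each word $x$, we join $(u,x)$ to $(v,x')$, where $x'$ is obtained by adding the label of $uv$, modulo $d$, to the letter of $x$ in position $b(u)$. Each old edge becomes a perfect matching, so the new graph is simple and $d$-regular.

\textit{Times and marks.} The new times are the words of $\{0,\dots,d+1\}^N$ in lexicographic order, position $N$ being the most significant. For $x\in[d]^N$ and $i\in[N]$, let $x^{i,-}$ and $x^{i,+}$ be obtained from $x$ by replacing its letters in positions $1,\dots,i$ by $0$ and by $d+1$, respectively. The marks of $(w,x)$ are the times $x^{i,-}$ and $x^{i,+}$ for $i\in X_w$, together with $x$ itself if $w\in V$.

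Consider an edge between $(u,x)$ and $(v,x')$, and let $i_1<\dots<i_s$ be the old marks of $u$ and $v$. The words $x$ and $x'$ agree above position $i_1=b(u)$. The new marks of the two endpoints are therefore
\[
x^{i_s,-}<\dots<x^{i_1,-}<x'<x^{i_1,+}<\dots<x^{i_s,+}.
\]
They alternate as required by (i), because $i_1$ and $i_s$ are marks of $u$, while $x'$ is a mark of $(v,x')$.

\textit{Orientation.} Fix a new time $t$. Let $\eta(x)$ be the largest position where $x$ and $t$ differ, with $\eta(x)=0$ if $x=t$. Define the \textit{level} of $(v,x')$ as $\eta(x')$ for $v\in V$, and the level of $(u,x)$ as $\max\{\eta(x),b(u)\}$ for $u\in U$. If these two vertices are adjacent, the level of $(u,x)$ also equals $\max\{\eta(x'),b(u)\}$. Their edge is present at time $t$ exactly when this level is at most $\max X_u$. A present edge is of one of two kinds.
\begin{itemize}
\item If $\eta(x')\ge b(u)$, both endpoints have level $\eta(x')$, and $uv$ is present at the old time $\eta(x')$. We copy its orientation at that time.
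\item If $\eta(x')<b(u)$, we orient the edge from $(u,x)$ to $(v,x')$, that is, towards the smaller level.
\end{itemize}

It remains to check (ii). The copied edges at a vertex come from distinct old edges at a single old time, so at most one of them is outgoing. An edge of the second kind requires $x'$ and $t$ to have the same letter in position $b(u)$. By the choice of the labels, this holds for at most one neighbor of $(u,x)$. Moreover, if such an edge exists, then $(u,x)$ has level $b(u)$. At that old time $u$ has out-degree $0$, so no copied edge leaves $(u,x)$. All out-degrees are thus at most $1$.

Levels do not increase along oriented edges, and they decrease along those of the second kind. A directed cycle would thus consist of edges copied from a single old time. It would project to a closed directed walk in an acyclic orientation, which is impossible.

Finally, let $i=\max X_u$, and let $t$ be $x^{i,-}$ or $x^{i,+}$, the first or the last mark of $(u,x)$. Every neighbor of $(u,x)$ then has level $i$. So all the edges of $(u,x)$ are copied from the old time $i$, at which $u$ has out-degree $0$.
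\end{proof}

\subsection{Conclusion and open directions}

A constant ratio is compatible with constant recourse for arriving jobs on unrelated machines. It is not compatible with departures, even for unit jobs that form a forest. Our results leave two gaps for orientations. First, the bounds of Corollary \ref{cor:both} are one exponential apart as functions of $\log^*n$. Second, Theorem \ref{th:upper} needs an out-degree that grows with $n$, however slowly. For out-degree $\Ocal(1)$ on forests, we only know that the recourse lies between $\Omega(2^{\log^*n})$ and $\Ocal(\log n)$. All our upper bounds are amortized, and we do not know to what extent they can be made worst-case. It would also be interesting to extend Theorem \ref{th:upper} to departing jobs with arbitrarily many possible machines.

\begin{thebibliography}{99}\small
\bibitem{AKNSS} N. Alon, H. Kaplan, G. Nivasch, M. Sharir, S. Smorodinsky. Weak $\epsilon$-nets and interval chains. \textit{J. ACM}, 2008.
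\bibitem{AAFPW} J. Aspnes, Y. Azar, A. Fiat, S. Plotkin, O. Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. \textit{J. ACM}, 1997.
\bibitem{ANR} Y. Azar, J. Naor, R. Rom. The competitiveness of on-line assignments. \textit{J. Algorithms}, 1995.
\bibitem{BB} E. Berglin, G. S. Brodal. A simple greedy algorithm for dynamic graph orientation. \textit{Algorithmica}, 2020.
\bibitem{BEM} S. Berndt, F. Eberle, N. Megow. Online load balancing with general reassignment cost. \textit{Oper. Res. Lett.}, 2022.
\bibitem{Ber} D. P. Bertsekas. The auction algorithm: a distributed relaxation method for the assignment problem. \textit{Ann. Oper. Res.}, 1988.
\bibitem{BLS} A. Borodin, N. Linial, M. E. Saks. An optimal on-line algorithm for metrical task system. \textit{J. ACM}, 1992.
\bibitem{BF} G. S. Brodal, R. Fagerberg. Dynamic representations of sparse graphs. \textit{WADS}, 1999.
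\bibitem{CC} C. Coester, R. Cosson. Randomized $k$-server in polynomial time. arXiv:2605.01497, 2026.
\bibitem{CV} R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \textit{Inform. Control}, 1986.
\bibitem{CM} R. Cosson, L. Massouli\'e. Barely random algorithms and collective metrical task systems. \textit{NeurIPS}, 2024.
\bibitem{EHR} P. Erd\H{o}s, A. Hajnal, R. Rado. Partition relations for cardinal numbers. \textit{Acta Math. Acad. Sci. Hungar.}, 1965.
\bibitem{GMW} M. Gairing, B. Monien, A. Woclaw. A faster combinatorial approximation algorithm for scheduling unrelated parallel machines. \textit{Theoret. Comput. Sci.}, 2007.
\bibitem{GKKV} E. F. Grove, M.-Y. Kao, P. Krishnan, J. S. Vitter. Online perfect matching and mobile computing. \textit{WADS}, 1995.
\bibitem{GKS} A. Gupta, A. Kumar, C. Stein. Maintaining assignments online: matching, scheduling, and flows. \textit{SODA}, 2014.
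\bibitem{HTZ} M. He, G. Tang, N. Zeh. Orienting dynamic graphs, with applications to maximal matchings and adjacency queries. \textit{ISAAC}, 2014.
\bibitem{HU} J. E. Hopcroft, J. D. Ullman. Set merging algorithms. \textit{SIAM J. Comput.}, 1973.
\bibitem{KKPS} T. Kopelowitz, R. Krauthgamer, E. Porat, S. Solomon. Orienting fully dynamic graphs with worst-case time bounds. \textit{ICALP}, 2014.
\bibitem{Kow} {\L}. Kowalik. Adjacency queries in dynamic sparse graphs. \textit{Inform. Process. Lett.}, 2007.
\bibitem{KLS} R. Krishnaswamy, S. Li, V. Suriyanarayana. Online unrelated-machine load balancing and generalized flow with recourse. \textit{STOC}, 2023.
\bibitem{LST} J. K. Lenstra, D. B. Shmoys, \'E. Tardos. Approximation algorithms for scheduling unrelated parallel machines. \textit{Math. Program.}, 1990.
\bibitem{NS} O. Neiman, S. Solomon. Simple deterministic algorithms for fully dynamic maximal matching. \textit{ACM Trans. Algorithms}, 2016.
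\bibitem{Wes} J. Westbrook. Load balancing for response time. \textit{J. Algorithms}, 2000.
\end{thebibliography}

\end{document}
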